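\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sI}{\mathcal I}
\newcommand{\sL}{\mathcal L}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
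\newcommand{\sU}{\mathcal U}
\newcommand{\sX}{\mathcal X}
\newcommand{\sY}{\mathcal Y}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fo}{\mathfrak o}
\newcommand{\ov}{\overline}

\begin{document}
\title{Zero-cycles on homogeneous bundles over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\emph{Abstract.}
We study zero-cycles on a bundle of homogeneous spaces over a variety with good reduction over a $p$-adic field. The stabilizers are arbitrary, and the bundle may degenerate wildly. We prove that the Chow group of zero-cycles of a smooth compactification is finite modulo every integer, under a condition on factors of type $E_6$ and $E_7$ when $p\le 3$. This proves a conjecture of Colliot-Th\'el\`ene for these varieties. They include Severi--Brauer schemes over such a base, and all quotients of affine space by finite linear groups.
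\end{quote}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$ and let $X$ be a smooth projective variety over $K$. Let $A_0(X)\subset \CH_0(X)$ be the group of classes of 0-cycles of degree zero. A conjecture of Colliot-Th\'el\`ene \cite{CT95} predicts that $\CH_0(X)/n$ is finite for every $n\ge 1$. If $X$ is rationally connected, then $A_0(X)$ has finite exponent \cite[Proposition~11]{CT05}. The prediction then becomes the conjecture of \cite{CT05} that $A_0(X)$ is finite.

For $n$ prime to $p$, this is a theorem of Saito and Sato \cite{SS}, combined with Gabber's alterations (see \cite{CT11}). Much less is known for $n=p$. The known cases include rational surfaces \cite{CT83}, quadric fibrations over the line \cite{PS}, varieties with good separably rationally connected reduction \cite{KS}, and products of curves whose Jacobians have split semi-ordinary reduction \cite{RS}. We refer to \cite{GR} for recent results on surfaces. For compactifications of connected linear groups, the main theorem of \cite{CT05} gives the finiteness of $A_0(X)$ up to $p$-primary torsion. The difficulty is wild ramification. In its presence, no regular model of $X$ is known, and the alterations which replace such a model have degree divisible by $p$.

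In this paper, we prove the conjecture for a class of varieties of arbitrary dimension and arbitrary ramification. A \emph{homogeneous space} of a linear group $G$ is a smooth variety $V$ with an action of $G$ which is transitive on geometric points. We make no assumption on the stabilizers, and $V(K)$ may be empty.

\begin{thm}\label{thm:main}
Let $Y$ be a smooth projective $K$-variety with good reduction. Let $G$ be a connected linear $K$-group, $\sP\to Y$ a $G$-torsor, and $V$ a homogeneous space of $G$. Assume that
\begin{itemize}
\item[$(*)$] $p\ge 5$, or $\sP$ is trivial, or $G$ has no factor of type $E_6$ or $E_7$.
\end{itemize}
Let $X$ be a smooth projective compactification of $\sP\times^G V$. Then $\CH_0(X)/n$ is finite for every $n\ge 1$.
\end{thm}

Neither $G$, $V$ nor $\sP$ is required to extend over the ring of integers. For instance, the theorem applies to every Severi--Brauer scheme over $Y$, however ramified its Brauer class is along the special fiber. It also applies to every torsor over $Y$ under a $K$-torus. Taking $Y=\Spec K$, we get the following.

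\begin{cor}\label{cor:main}
Let $X$ be a smooth projective $K$-variety which is stably birational to a homogeneous space of a connected linear group. Then $A_0(X)$ is finite. This holds in particular if $X$ is birational to $\A^n/H$ for a finite subgroup $H\subset \mathrm{GL}_n$.
\end{cor}

The hardest stabilizers for our purposes are the non-abelian $p$-groups. Over number fields, Harpaz and Wittenberg \cite{HW} proved the Brauer--Manin conjecture for 0-cycles on homogeneous spaces with arbitrary stabilizers. The corollary shows that the $p$-adic groups of degree zero which enter their theorem are finite.

We deduce Theorem~\ref{thm:main} from a bound on ramification. The \emph{ramification index} of a closed point means that of its residue field over $K$.

\begin{thm}\label{thm:ram}
Let $X$ be as in Theorem~\ref{thm:main}. There is an integer $\mu$ such that $\CH_0(X)/p$ is generated by closed points of ramification index at most $\mu$.
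\end{thm}

Let us describe the proof. A point of $X$ over a field $L$ is governed by a torsor under a finite $p$-group. If $L$ has large ramification index $e$, we place $\Spec \sO_L$ on a regular germ of surface whose special fiber has two branches, of multiplicities $m$ and $e-m$. A Bertini argument then moves the point onto these branches. The torsor has to extend to the surface, and there is an obstruction in $\Z/p$ at each step of a central series. We remove all these obstructions by extending the torsor, at the same time, along a pro-$p$ cover of the affine line which contains the first branch at infinity.

\begin{remk}
The conjecture for general rationally connected varieties is not settled here. In particular, our method does not treat bundles which degenerate along a divisor of $Y$.
\end{remk}

We use several ideas from the literature. The reduction to Picard groups of relative curves is due to Bloch \cite[Appendix~A]{EW}. We test the regularity of a hypersurface section on the reduced special fiber, as Binda and Krishna do in \cite[Proposition~2.3]{BK}. The descent on residue degrees in Proposition~\ref{prop:finite} is modeled on an argument of Deligne \cite{EK}. The passage from a local field to the affine line is that of Katz and Gabber \cite{Katz}, and the splitting of a wild branch point has an analogue in Pop's proof of the Oort conjecture \cite{Pop}. The idea of lowering the cohomological dimension while keeping a given element a norm is due to Izquierdo and Lucchini Arteche \cite{ILA}. Lemma~\ref{lem:sylow} is a variant of the reduction to finite subgroups in \cite{CGR}.

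In \S~\ref{sec:bounded}, we show that points of bounded ramification generate a finite group modulo $p$. The surface is constructed in \S~\ref{sec:split}. We treat torsors under quasi-trivial groups in \S~\ref{sec:curves}, and complete the proofs in \S~\ref{sec:proof}.

\section{Zero-cycles of bounded ramification}\label{sec:bounded}

The two results of this section do not involve algebraic groups. The first produces points of small ramification index, and the second bounds the group which such points generate.

\subsection{Setting}
We write $O$ for the ring of integers of $K$, $\pi$ for a uniformizer, $k$ for the residue field and $\Gamma_K$ for the absolute Galois group. We let $O_n$ be the unramified extension of $O$ of degree $n$. The Henselizations of $O[t]$ and $k[t]$ at the origin of $\A^1_k$ are denoted by $O\{t\}$ and $k\{t\}$.

If $X$ is proper over $K$ and $L/K$ is finite, a point $x\in X(L)$ has a class $[x]\in\CH_0(X)$, defined by push-forward. We let $\CH_0^{\le\mu}(X)$ be the subgroup generated by the closed points of ramification index at most $\mu$.

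\subsection{A moving lemma on relative curves}

\begin{lem}\label{lem:move}
Let $S$ be an integral flat $O$-scheme of finite type and of dimension two. Let $z$ be a closed point of the special fiber at which $S$ is regular. Assume that the components of the special fiber through $z$ have multiplicity at most $\mu$. Let $C$ be the smooth projective curve with the same function field as $S$, and let $C^\circ\subset C$ be open and dense. Then every closed point of $C$ which specializes to $z$ is linearly equivalent to a divisor supported on points of $C^\circ$ of ramification index at most $\mu$.
\end{lem}

\begin{proof}
Embed a regular affine neighborhood of $z$ in a normal projective model of $C$. Since $O$ is Henselian, we can contract the components of the special fiber which miss $z$ \cite[\S~6.7]{BLR}. We get a normal projective model $\sC$ whose multiplicities are all at most $\mu$. The closure of the given point is a Cartier divisor on $\sC$. So it suffices to represent every very ample line bundle $\sL$ on $\sC$ by a divisor of the required kind.

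Let $T$ be a dense open subset of the reduced special fiber along which both this fiber and $\sC$ are regular. We choose it to contain no specialization of a point of $C\setminus C^\circ$. Embed $\sC$ by $\sL$. By \cite[Theorem~1.2]{Poonen}, for every large $d$ there is a form of degree $d$ over $k$ whose zeros on the reduced special fiber are simple and lie in $T$. Lift it to a form $f$ over $O$.

Let $y$ be one of these zeros and let $\tau$ be a local equation of $T$ at $y$. Then $f$ and $\tau$ generate the maximal ideal of $\sO_{\sC,y}$. Hence $\sO_{\sC,y}/(f)$ is a discrete valuation ring with uniformizer $\tau$. Its ramification index is the multiplicity of the special fiber at $y$. The assertion thus holds for $\sL^d$ and $\sL^{d+1}$, and therefore for $\sL$.
\end{proof}

\subsection{Finiteness for bounded ramification}

\begin{prop}\label{prop:finite}
Let $X$ be smooth and projective over $K$. For every $\mu$, the image of $\CH_0^{\le\mu}(X)$ in $\CH_0(X)/p$ is finite.
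\end{prop}

\begin{proof}
\emph{Step 1: reduction to $\mu=1$.}
Let $X_e$ be a smooth compactification of the variety of \'etale subschemes of $X$ of degree $e$. The universal family induces a map $\CH_0(X_e)\to\CH_0(X)$. A closed point $x$ of ramification index $e$ defines a point of $X_e$ over the maximal unramified subfield of $K(x)$, and the class of this point maps to $[x]$. It therefore suffices to treat $\mu=1$.

By the existence of weak N\'eron models \cite[\S~3.5]{BLR} and the local structure of \'etale morphisms, all unramified points of $X$ come from $O_n$-points of finitely many schemes
\[
\sU=\Spec O[x_1,\dots,x_d,y,1/h]/(f).
\]
Here $\sU_K$ is open in $X$, the polynomial $f$ is monic in $y$, and $f_y=\partial f/\partial y$ divides $h$. We fix one such $\sU$ and set $\delta=\deg_y f$. We also fix an integer $N>p\,v_K(p)/(p-1)$.

\emph{Step 2: auxiliary curves.}
Let $g\colon\A^1_O\to\A^d_O$ be given by polynomials of degree at most $n$. Then $\sC^\circ=\A^1\times_{\A^d}\sU$ is \'etale over $\A^1_O$. Choose a large integer $c$, depending only on $f$ and $h$. Homogenizing $f(g(t),y)$ with $y$ of weight $cn$, we get a finite flat cover $\sC\to\P^1_O$ of degree $\delta$. On $\sC$, the polynomial $h$ becomes a section of the pull-back of $\sO(c^2n)$. This section is divisible by $f_y$, and its non-vanishing locus is $\sC^\circ$.

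The smooth compactification of $\sC^\circ_K$ maps to $\sC$ and to $X$. This gives a homomorphism $\Pic(\sC)\to\CH_0(X)$. If $Z\subset\sC^\circ$ is finite \'etale over $O$, then $\sO(Z)$ is sent to $[Z_K]$. We call such a $Z$ an \emph{\'etale divisor}.

Put $\sC_N=\sC\otimes O/\pi^N$. On the formal completion of $\sC$, the $p$-th power map $1+\pi^{N-v_K(p)}\sO\to 1+\pi^N\sO$ is bijective. By the existence theorem for formal schemes, it follows that
\begin{equation}\label{eq:rigid}
\ker\bigl(\Pic(\sC)\to\Pic(\sC_N)\bigr)\subset p\Pic(\sC).
\end{equation}

Suppose that $x,x'\in\sU(O_j)$ are congruent modulo $\pi^N$. Write their images in $\A^d$ as $a$ and $a+\pi^Nb$. Working over $O_j$ with $g(t)=a+tb$, we get two \'etale divisors with the same restriction to $\sC_N$. So $[x]=[x']$ in $\CH_0(X)/p$. Hence $\sU(O_j)$ has finite image in $\CH_0(X)/p$ for each $j$.

Now let $x\in\sU(O_n)$ and write $O_n=O[\theta]$. The image of $x$ in $\A^d$ is $g(\theta)$ for some $g$ of degree less than $n$. Then $(\theta,x)$ is an \'etale divisor on the corresponding curve. By \eqref{eq:rigid}, the proposition will follow from the next claim.

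\emph{Claim.} If $n$ is large in terms of $\sU$, the class in $\Pic(\sC_N)$ of any \'etale divisor is a combination of classes of \'etale divisors of degree less than $n$.

\emph{Step 3: a filtration.}
Let $\Gamma^\circ=\sC^\circ_k$, let $\ov\Gamma\subset\sC$ be its reduced closure, and let $\Gamma$ be the normalization of $\ov\Gamma$. Let $\sI\subset\sO_{\sC_N}$ be the ideal defined by $h^{\delta N}$. The curve $\sC_N$ is Cohen--Macaulay and its generic local rings have length at most $\delta N$. So $\sI$ is supported on $\ov\Gamma$. Put
\[
\sF^0=\ker\bigl(\sO_{\sC_N}^\times\to(\sO_{\sC_N}/\sI)^\times\bigr),\qquad \sF^i=1+\pi^i\sI\quad(1\le i\le N).
\]
\'Etale divisors have classes in $H^1(\sC_N,\sF^0)$. We shall show that those of degree less than $n$ generate this group.

Modulo a subsheaf with finite support, $\sF^i/\sF^{i+1}$ is $(1+\sI\sO_{\ov\Gamma})^\times$ for $i=0$, and $\sI\sO_{\ov\Gamma}$ for $0<i<N$. Let $\mathfrak d=(\delta N+1)\dv_\Gamma(h)$. Since $f_y$ lies in the conductor of $\Gamma\to\ov\Gamma$, the sheaf $\sO_\Gamma(-\mathfrak d)$ is contained in $\sI\sO_{\ov\Gamma}$, and the two agree on $\Gamma^\circ$. Thus $H^1(\sC_N,\sF^0)$ has a finite filtration. Its first graded piece is a quotient of the ray class group $\Pic(\Gamma,\mathfrak d)$, and the others are quotients of $H^1(\Gamma,\sO(-\mathfrak d))$.

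Let $P\in\Gamma^\circ$ be a closed point and let $u\in\sO_{\sC,P}$ lift a local parameter of $\Gamma^\circ$. Then $u$ defines an \'etale divisor $Z$ of degree $\deg P$, whose class in the first graded piece is $[P]$. For $a\in\sO_{\sC,P}$ and $i\ge1$, the function $u+\pi^ia$ defines another such divisor $Z'$. The class of $Z'-Z$ lies in the $i$-th step of the filtration. It is represented there by the principal part $a/u$.

\emph{Step 4: the Weil bounds.}
It remains to see that the points of $\Gamma^\circ$ of degree less than $n$ generate $\Pic(\Gamma,\mathfrak d)$, and that simple poles at these points span $H^1(\Gamma,\sO(-\mathfrak d))$. We may argue on one component of $\Gamma$. Its field of constants $\mathbb F_q$ has degree at most $\delta$ over $k$. Both $\deg\mathfrak d$ and, by the Hurwitz formula, the genus are $O(n)$.

The number of points of degree less than $n$ thus grows exponentially with $n$. For large $n$, no non-zero section of $\omega_\Gamma(\mathfrak d)$ vanishes at all of them. Serre duality gives the assertion on simple poles.

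Let $\chi$ be a character of finite order of $\Pic(\Gamma,\mathfrak d)$ which is trivial on these points. Put $j=\lfloor n/\delta\rfloor-2$. The character sum of $\chi$ over $\Gamma^\circ(\mathbb F_{q^j})$ equals $\#\Gamma^\circ(\mathbb F_{q^j})=q^j+O(nq^{j/2})$. If $\chi$ were non-trivial in degree zero, this sum would be $O(nq^{j/2})$ by Weil's theorem. So for large $n$, the character $\chi$ factors through the degree. It is trivial in degrees $j$ and $j+1$, hence trivial. This proves the claim.
\end{proof}

\section{Splitting the ramification index}\label{sec:split}

This section contains the main construction. Throughout, we assume that $\mu_p\subset K$.

\subsection{Statement}
A \emph{$p$-tower of length $\ell$} over a $K$-scheme $S$ is a sequence
\[
\sG=\sG_\ell\to\cdots\to\sG_1\to\sG_0=S
\]
in which each arrow is a gerbe banded by $\mu_p$. The obstruction to lifting a point of $\sG_i(S')$ to $\sG_{i+1}$ lies in $H^2(S',\mu_p)$. If it vanishes, the isomorphism classes of lifts form a torsor under $H^1(S',\mu_p)$.

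Put $D=\Spec O\{t\}[1/p]$. Let $L/K$ be totally ramified of degree $e$, with
\[
\sO_L=O[t]/(t^e-\pi w(t)),\qquad \deg w<e,\quad w(0)\in O^\times .
\]
We view $\Spec L$ as a closed point of $D$.

\begin{thm}\label{thm:split}
Let $\sG$ be a $p$-tower over $D$ and let $x$ be a section of $\sG$ over $\Spec L$. Let $0<m<e$. Assume that the fiber of $\sG$ at $t=0$ has a point over $K(\pi_0^{1/m})$ for every uniformizer $\pi_0$ of $K$. Then there is a surjection of $O\{t\}$-algebras $R\to\sO_L$ with the following properties.
\begin{enumerate}
\item $R$ is the Henselization of a two-dimensional flat $O$-scheme of finite type at a regular closed point. Its special fiber has two branches, of multiplicities $m$ and $e-m$.
\item $x$ extends to a section of $\sG$ over $R[1/p]$.
\end{enumerate}
\end{thm}

We shall use two classical facts on Brauer groups.
\begin{itemize}
\item[(W)] Let $F$ be a Henselian discrete valuation field of characteristic zero with uniformizer $\varpi$, whose residue field $\kappa$ is perfect of characteristic $p$. Every element of $\Br(F)[p]$ is the cyclic class $(\psi,\varpi)$ for a unique $\psi\in H^1(\kappa,\Z/p)$. This follows from Witt's theorem and the vanishing of $\Br(\kappa)[p]$.
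\item[(P)] Let $R$ be a regular domain of dimension two, flat over $O$. Suppose that a class in $\Br(R[1/p])$ vanishes over the Henselization of $\operatorname{Frac}R$ at each height one prime containing $p$. Then it comes from $\Br(R)$, by the purity theorem of Auslander and Goldman. In particular, it is zero if $R$ is Henselian local with finite residue field.
\end{itemize}
Fact (P) passes to the filtered colimits considered below.

\subsection{A perfect base}
Consider the maximal pro-$p$ \'etale cover of $\Spec\ov k[z]$. Using the rational point $z=0$, we descend it to a geometrically connected cover of $\Spec k[z]$ with a rational point $o$ above $z=0$. It is the limit of a sequence of finite \'etale covers $U_j$, each geometrically Galois under a $p$-group. Let $A$ be the perfection of $\varinjlim\sO(U_j)$, and let $A_o\subset A$ be the ideal of $o$.

The inertia groups above $z=\infty$ generate the geometric Galois group of $U_j$, because $\P^1_{\ov k}$ is simply connected. They are conjugate subgroups of a $p$-group, so each of them is the whole group. The smooth compactification $\ov U_j$ therefore has a single point at infinity, and this point is rational.

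Let $\fo$ be the perfection of the union of the Henselian local rings at these points. It is a Henselian valuation ring with residue field $k$. We write $\fm$ for its maximal ideal and $\kappa$ for its fraction field. We put $s=1/z\in\fm$.

\begin{lem}\label{lem:base}
We have $\kappa=A_o+\fo$, and
$H^1(k,\Z/p)=H^1(A,\Z/p)=H^1(\kappa,\Z/p)$.
\end{lem}

\begin{proof}
By construction, $\Spec(A\otimes\ov k)$ is connected and has no non-trivial $\Z/p$-cover. This gives $H^1(k,\Z/p)=H^1(A,\Z/p)$.

The group $\kappa/(A+\fo)$ is the colimit of the groups $H^1(\ov U_j,\sO)$ along pull-back and Frobenius. Over $\ov k$, each of these is the sum of a part on which Frobenius is nilpotent and a part spanned by classes of \'etale $\Z/p$-covers. Both parts die in the colimit. Hence $\kappa=A+\fo=A_o+\fo=A+\fm$.

By Hensel's lemma, every element of $\fm$ has the form $a^p-a$. So $H^1(A,\Z/p)\to H^1(\kappa,\Z/p)$ is onto by Artin--Schreier theory. It is injective because the residue field of $\fo$ is $k$.
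\end{proof}

Write $\fo$ as an increasing union of rings $k\{s_j\}$, with $s_j=\ov\phi_j(s_{j+1})$. Lift $\ov\phi_j$ to an element of $s_{j+1}O\{s_{j+1}\}$. This defines maps between the rings $\Lambda_j=O\{s_j\}$. Their colimit $\Lambda$ is flat over $O$ and satisfies $\Lambda/\pi=\fo$. It has an augmentation $\Lambda\to O$, sending every $s_j$ to zero. The kernel $\Lambda^+$ of the augmentation surjects onto $\fm$.

Let $\mathbb K$ be the completed fraction field of $\Lambda_{(\pi)}$. It has uniformizer $\pi$ and residue field $\kappa$. Since $\fo$ is perfect, the Teichm\"uller lift $[s]\in\mathbb K$ is a $\pi$-adic limit of elements of $\Lambda^+$.

\subsection{The two surfaces}
Define the polynomial
\[
g(\varpi,z)=\varpi^m(\varpi z^e-1)^{e-m}-\pi w(\varpi z^{e-m}).
\]
The quotient of $O[z^{1/p^\infty},\varpi]/(g)$ by $\varpi$ is $k[z^{1/p^\infty}]$. Henselize this ring along $\varpi$, and let $\sA$ be the ind-finite \'etale extension of the result with $\sA/\varpi=A$. It is a filtered colimit of regular domains of dimension two in which $\varpi$ is prime and $\pi/\varpi^m$ is a unit. We make $\sA$ an $O\{t\}$-algebra by $t\mapsto\varpi z^{e-m}$, and we put $B'=\sA[1/p]$.

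The point $o$ gives a surjection $\sA\to\sO_{L'}$ which kills all roots of $z$. Here
\[
L'=K(\varpi),\qquad \varpi^m=(-1)^{e-m}\pi w(0).
\]
The resulting $L'$-point of $D$ lies over $t=0$.

The polynomial $g(\,\cdot\,,[s]^{-1})$ has an Eisenstein factor of degree $m$ over $\mathbb K$. Let $F$ be generated over $\mathbb K$ by a root $\varpi$ of this factor. Sending $z^{1/p^n}$ to $[s^{-1/p^n}]$, we get a map $\sA\to\sO_F$ which lifts the inclusion $A\subset\kappa$.

For $\sigma\in\Lambda^+$ lifting $s$, and for all $j$ with $\sigma\in\Lambda_j$, we put
\[
R_j=\Lambda_j[t]/\bigl(t^mu^{e-m}-\pi w(t)\bigr),\qquad u=t-\sigma^m .
\]
This is a Henselian local ring, and it is regular with parameters $s_j$ and $t$. We have $R_j/s_j=\sO_L$ and $R_j/t\cong R_j/u\cong k\{s_j\}$. Thus $R_j$ satisfies (1) of Theorem~\ref{thm:split}. We put $R_\infty=\varinjlim R_j$ and $B=R_\infty[1/p]$.

Under the substitution $t=\varpi\sigma^{m-e}$, the equation of $R_j$ becomes $g(\varpi,\sigma^{-1})=0$. If $\sigma$ is close to $[s]$, then Newton's lemma gives a root $\varpi_\sigma\in F$ of this equation which is close to $\varpi$. We get a map $B\to F$ with $t\mapsto\varpi_\sigma\sigma^{m-e}$. It identifies $F$ with the completion of $\operatorname{Frac}B$ at the prime $(t)$.

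We now have two $F$-points of $D$, one through $B$ and one through $B'$. The first tends to the second as $\sigma\to[s]$. The tower $\sG$ is defined over a scheme $U$ which is \'etale over $\A^1_K$. It becomes constant over the Henselization of $U_F$ at any $F$-point. By the implicit function theorem, its fibers at sufficiently close $F$-points are isomorphic as towers.

We fix $\sigma$ so close to $[s]$ that this applies to our two points, and that $\varpi_\sigma/\varpi$ is a principal unit. We also fix an identification of the two pull-backs of $\sG$ to $F$.

\subsection{The cohomology of the surfaces}

\begin{lem}\label{lem:H2B}
The map $H^2(B,\mu_p)\to H^2(L,\mu_p)\oplus H^2(F,\mu_p)$ is injective.
\end{lem}

\begin{proof}
The rings $R_j$ are factorial, so $H^2(B,\mu_p)=\Br(B)[p]$. Let $\alpha$ be in the kernel. By (W) and Lemma~\ref{lem:base}, its restriction to the Henselization at $(u)$ is $(\psi,u)$ with $\psi\in H^1(k,\Z/p)$. The class $(\psi,u)$ is defined on $B$. It vanishes over $F$, since $u$ is a unit there. So $\alpha-(\psi,u)$ vanishes at both primes above $p$, and (P) gives $\alpha=(\psi,u)$. Now $u$ maps to a uniformizer of $L$, whose residue field is $k$. As $\alpha$ vanishes over $L$, we get $\psi=0$.
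\end{proof}

\begin{lem}\label{lem:H2A}
The map $H^2(B',\mu_p)\to H^2(L',\mu_p)$ is injective.
\end{lem}

\begin{proof}
Since $(\sA,\varpi)$ is a Henselian pair, $\sA$ and $A$ have the same Picard and Brauer groups \cite{Strano}. These groups are uniquely $p$-divisible because $A$ is perfect. By regularity, $\Pic(B')$ is a quotient of $\Pic(\sA)$. Hence $H^2(B',\mu_p)=\Br(B')[p]$.

Let $\alpha\in\Br(B')[p]$. By (W), it equals $(\psi,\varpi)$ over the Henselization at $(\varpi)$, with $\psi\in H^1(\operatorname{Frac}A,\Z/p)$. We claim that $\psi$ is unramified on $\Spec A$.

To see this, descend $\alpha$, $\psi$ and this equality to a regular surface in the colimit. Suppose that $\psi$ ramifies at a closed point of the curve $\varpi=0$. Let $S$ be the Henselian local ring of the surface at this point. Let $k'$ be its residue field and $O'$ the corresponding unramified extension of $O$. Choose $v$ such that $\varpi$ and $v$ are parameters of $S$. Then $S$ is finite and flat over $O'\{v\}$.

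For any $\psi'\in H^1(k',\Z/p)$, the character $\psi-\psi'$ defines a totally ramified extension $k'\{v\}\subset k'\{v'\}$. Lift it to a map $O'\{v\}\to O'\{v'\}$ which sends $v$ into $(v')$. The base change $S'$ of $S$ is regular with parameters $\varpi$ and $v'$. By (P), we have $\alpha=(\psi',\varpi)$ on $S'[1/p]$.

Restrict this equality to $S'/v'=S/v$, which is a discrete valuation ring with uniformizer $\varpi$. We find that $\psi'$ is the residue of $\alpha$ on $(S/v)[1/p]$. This is absurd, since $\psi'$ was arbitrary. The claim follows.

Lemma~\ref{lem:base} now shows that $\psi\in H^1(k,\Z/p)$. By (P), the class $\alpha-(\psi,\varpi)$ lies in $\Br(\sA)[p]=0$. Finally, $\varpi$ is a uniformizer of $L'$, whose residue field is $k$. So $\alpha$ vanishes over $L'$ only if $\psi=0$.
\end{proof}

\begin{lem}\label{lem:units}
The following map is surjective:
\[
B^\times\times B'^\times\to L^\times/p\times F^\times/p\times L'^\times/p,\qquad (b,b')\mapsto(b,\,b/b',\,b').
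\]
\end{lem}

\begin{proof}
The map $B'^\times\to L'^\times/p$ is onto, so we may assume that the third component is trivial. We use a power of $t$ to make the second component a unit. We then use $u$ and $R_\infty^\times$ to make the first component trivial. As $\kappa$ is perfect, it remains to reach $(1,a,1)$ for a principal unit $a$ of $F$.

Let $U^i=1+\varpi^i\sO_F$. We have $U^i/U^{i+1}=\kappa$ for $i\ge1$, and $U^i$ consists of $p$-th powers for large $i$. Consider two families of units.
\begin{itemize}
\item The elements $1+\lambda t^i\in B^\times$, with $\lambda\in\Lambda^+$, are trivial in $L$. Their images in $U^i/U^{i+1}$ fill $s^{-(e-m)i}\fm$, which contains $\fo$ because $e>m$.
\item The elements $1+\lambda'\varpi^i\in B'^\times$, with $\lambda'\in\ker(\sA\to\sO_{L'})$, are trivial in $L'$. Their images fill $A_o$.
\end{itemize}
Since $\kappa=A_o+\fo$, we conclude by successive approximation.
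\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
By hypothesis, $\sG$ has a section $x'$ over $L'$. We construct, by induction on $i$, sections $b_i$ of $\sG_i$ over $B$ and $b_i'$ of $\sG_i$ over $B'$, together with isomorphisms
\[
b_i|_L\cong x,\qquad b_i|_F\cong b'_i|_F,\qquad b'_i|_{L'}\cong x'
\]
in $\sG_i$. There is nothing to do for $i=0$.

The obstruction to lifting $b'_i$ vanishes over $L'$, so it is zero by Lemma~\ref{lem:H2A}. The obstruction to lifting $b_i$ then vanishes over $F$ and over $L$, so it is zero by Lemma~\ref{lem:H2B}. Choose lifts of both sections. The failure of the three isomorphisms to lift is an element of $H^1(L,\mu_p)\times H^1(F,\mu_p)\times H^1(L',\mu_p)$. By Lemma~\ref{lem:units}, we can remove it by twisting the lifts by Kummer classes. This completes the induction.

The section $b_\ell$ is defined over $R_j[1/p]$ for some $j$. We take $R=R_j$.
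\end{proof}

\section{Torsors over $p$-adic curves}\label{sec:curves}

Theorem~\ref{thm:split} provides curves which map to a gerbe. In this section, we show how rational equivalences on such curves give rational equivalences on $X$.

We fix $G$ as in Theorem~\ref{thm:main}. By \cite[\S~3]{CT08}, there is a central extension
\begin{equation}\label{eq:flasque}
1\to Z\to G'\to G\to1
\end{equation}
in which $Z$ is a torus and $G'$ is \emph{quasi-trivial}. This means that the reductive quotient of $G'$ is an extension of a quasi-trivial torus by a simply connected semisimple group. For a $G$-torsor $P$, we write $G'_P$ for the corresponding inner twist of $G'$.

We recall three known results.
\begin{enumerate}
\item A quasi-trivial group over a $p$-adic field has no non-trivial torsors, and all its rational points are $R$-equivalent. This rests on theorems of Kneser and Voskresenski\u{\i}; see \cite{Vos} and \cite[\S~8]{CT08}.
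\item Let $M$ be a field of characteristic zero whose absolute Galois group is pro-$p$ of cohomological dimension at most $2$. An absolutely almost simple simply connected $M$-group has no non-trivial torsors, provided that its Tits algebras have index at most $3$ in type $E_6$, and at most $4$ in type $E_7$. These are known cases of Serre's Conjecture~II; see \cite{BP}, \cite{Gille01} and \cite{Gille19}.
\item Over a semi-local regular domain containing $\Q$, a generically trivial torsor under a reductive group scheme is trivial \cite{FP}. The same then holds for $G'_P$, since torsors under its unipotent radical are trivial on affine schemes.
\end{enumerate}

\begin{lem}\label{lem:cd}
Let $F$ be the function field of a curve over $K$ and let $h\in F^\times$. Choose $\lambda\in\Z_p\setminus\Q$ and integers $\lambda_a\equiv\lambda \pmod{p^a}$. Choose $p^a$-th roots $h_a$ of $h\pi^{-\lambda_a}$ such that the fields $F_a=F(h_a)$ increase. Then $M=\bigcup_aF_a$ has $p$-cohomological dimension at most $2$.
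\end{lem}

\begin{proof}
Let $F'$ be a finite extension of $F(\mu_p)$ and let $\xi\in H^3(F',\mu_p^{\otimes2})$. It suffices to show that $\xi$ vanishes over $F'F_a$ for large $a$. Choose a regular projective model of $F'$ over $O$. We arrange that the special fiber, the divisor of $h$, and the curves along which $\xi$ has a non-zero residue together form a strict normal crossing divisor.

Suppose that $\xi\ne0$ over $F'F_a$. By Kato's Hasse principle \cite[Proposition~5.2]{Kato}, it has a non-zero residue along some curve of a regular model of $F'F_a$. This residue is a Brauer class over a local or a global field, so it has a non-zero local invariant. Hence there is a discrete valuation $\nu$ of rank two on $F'F_a$, with finite residue field, over whose Henselization $\xi$ is non-zero. Let $\Delta\cong\Z^2$ be its value group and let $z$ be its center on the model of $F'$.

Let $F'_z$ be the fraction field of the Henselian local ring at $z$. By \cite[Theorem~5.2]{Saito}, a class in $H^3(F'_z,\mu_p^{\otimes2})$ is determined by its invariants at the height one primes, and these invariants have sum zero. It follows that $z$ is one of the finitely many crossing points. It also follows that $\xi=(\psi,u,v)$ over $F'_z$, where $u$ and $v$ define the two branches and $\psi$ is unramified.

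This symbol vanishes at $\nu$ if $\nu(u)$ and $\nu(v)$ are dependent in $\Delta/p$. So they form a basis of $\Delta\otimes\Z_p$. Up to units at $z$, the functions $h$ and $\pi$ are monomials in $u$ and $v$. Let $\mathbf h,\mathbf n\in\Z^2$ be their exponents, so that $\mathbf n\neq0$. Since $h\pi^{-\lambda_a}$ is a $p^a$-th power, we get $\mathbf h\equiv\lambda\mathbf n\pmod{p^a}$. As $\lambda\notin\Q$, this bounds $a$.
\end{proof}

\begin{prop}\label{prop:curve}
Let $C$ be a smooth projective curve over $K$, let $C^\circ\subset C$ be open and dense, and let $P$ be a $G$-torsor on $C^\circ$. Assume that $(*)$ holds with $P$ in place of $\sP$. Let $Q\to C^\circ$ be a $G'_P$-torsor with a morphism to a proper $K$-scheme $X$.
\begin{enumerate}
\item[(a)] For each closed point $c\in C^\circ$, the fiber $Q_c$ has a $K(c)$-point. The class $\gamma(c)\in\CH_0(X)$ of its image does not depend on the choice of this point.
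\item[(b)] If $h\in K(C)^\times$ and $\dv(h)$ is supported in $C^\circ$, then $\gamma(\dv h)\in p\,\CH_0(X)$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (a) follows from (1). Applying (1) over a finite extension $L/K(c)$, we also see that any point of $Q_c(L)$ has class $[L:K(c)]\gamma(c)$.

For (b), apply Lemma~\ref{lem:cd} to $F=K(C)$ and $h$. Let $M_p$ be the fixed field of a Sylow pro-$p$ subgroup of $\Gamma_M$. The condition on Tits algebras in (2) holds over $M_p$ by $(*)$. Indeed, these algebras are split if $p\ge5$. If $P$ is trivial, they come from $p$-adic fields, where the index equals the exponent. By (2), Shapiro's lemma and Hilbert's Theorem~90, the torsor $Q$ has a point over $M_p$.

Thus $Q$ has a point over an extension $F''$ of some $F_a$, with $[F'':F_a]$ prime to $p$. Write $[F'':F]=p^br$ with $p\nmid r$. Then $b\le a$, because $[F_{i+1}:F_i]\le p$ for every $i$. Let $f\colon C''\to C$ be the corresponding cover. We have
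\[
r\dv(h)=p^{a-b}f_*\dv(h_a).
\]
By (3), there is a rational section of $f^*Q$ which is defined along $\dv(h_a)$. It gives a morphism $C''\to X$. The push-forward of $\dv(h_a)$ along this morphism is $\gamma(f_*\dv h_a)$, and it is zero in $\CH_0(X)$. Hence $r\gamma(\dv h)=0$, which proves (b).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We now combine the preceding sections. We keep the extension \eqref{eq:flasque}, and we write $X^\circ=\sP\times^GV$ and $\sX=[V/G]$. A point $\xi$ of $\sX$ is a $G$-torsor $P_\xi$ with an equivariant map to $V$. A point of $X^\circ$ is the same as a point $y$ of $Y$, a point $\xi$ of $\sX$, and an isomorphism $y^*\sP\cong P_\xi$.

\subsection{Reduction of the stabilizer}

\begin{lem}\label{lem:sylow}
There are a finite extension $K_1/K$ and $p$-towers $\sX_1\to\sX_2\to\cdots$ over $K_1$, mapping compatibly to $\sX$, with the following properties.
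\begin{enumerate}
\item $K_1$ contains $\mu_p$, and $Z$ is split by a Galois $p$-extension of $K_1$.
\item If $L/K$ is finite, every point of $\sX(L)$ lifts to some $\sX_r$ over an extension of $L$ of degree prime to $p$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a point of $V(\ov K)$, with stabilizer $H\subset G_{\ov K}$. Let $\sE$ be its stabilizer in $G(\ov K)\rtimes\Gamma_K$, where the topology is the one in which $\Gamma_K$ is open. Then $\sE$ is an extension of $\Gamma_K$ by the discrete group $H(\ov K)$.

We use the dictionary of \cite{Springer}. A point of $\sX(L)$ corresponds to a continuous section of $\sE$ over $\Gamma_L$, whose image we call $\Delta$. A compact open subgroup $E\subset\sE$ with image $\Gamma_{K_1}$ defines a gerbe over $K_1$ which maps to $\sX$. Its band is the finite group $S=E\cap H(\ov K)$. A point lifts to this gerbe if $\Delta$ is conjugate to a subgroup of $E$. If $S$ is a $p$-group on which $E$ acts through a $p$-group, then $S$ has an $E$-central series with quotients $\Z/p$. The gerbe is then a $p$-tower, provided that $\mu_p\subset K_1$.

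Let $T$ be a maximal torus of $H$ and let $\sN\subset\sE$ be its normalizer. A section defines an $L$-form of $H$, and this form has a maximal torus over $L$. So every $\Delta$ is conjugate to a subgroup of $\sN$.

Let $W$ be the centralizer of $T$ in $H^\circ$. It is the product of $T$ and a unipotent group, and $\sN/W(\ov K)$ is profinite. Let $\Sigma$ be a Sylow pro-$p$ subgroup of this quotient. The group $W(\ov K)/T[p^\infty]$ has an $\sN$-stable central series whose quotients are uniquely $p$-divisible. Such modules have no higher cohomology for pro-$p$ groups. Hence $\sN/T[p^\infty]$ has a continuous section over $\Sigma$, and any two sections over a closed subgroup of $\Sigma$ are conjugate.

Let $\Pi\subset\sN$ be the preimage of such a section. Every pro-$p$ subgroup of $\sN$ is then conjugate to a subgroup of $\Pi$. Since $\Pi$ is an extension of $\Sigma$ by $T[p^\infty]$, we can write $\Pi=\Pi_1T[p^\infty]$ with $\Pi_1$ a compact pro-$p$ group.

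Choose a compact open subgroup $N_0\subset\sN$ normalized by $\Pi_1$. We take it so small that the following hold.
\begin{itemize}
\item $N_0$ acts trivially on $\mu_p$ and on the character groups of $T$ and $Z$.
\item $N_0$ centralizes the finite group $\Pi_1\cap H(\ov K)$, and $\Pi_1N_0\cap H(\ov K)=\Pi_1\cap H(\ov K)$.
\end{itemize}
Put $E_r=\Pi_1N_0T[p^r]$. These groups have a common image $\Gamma_{K_1}$, which satisfies (1). Each $E_r\cap H(\ov K)$ is a $p$-group on which $E_r$ acts through a $p$-group. We let $\sX_r$ be the associated $p$-tower.

After conjugation, a Sylow pro-$p$ subgroup of $\Delta$ lies in $\Pi$. By compactness, it lies in some $E_r$. Then $\Delta\cap E_r$ is open in $\Delta$ and has index prime to $p$. This proves (2).
\end{proof}

\subsection{A gerbe of liftings}
The map from $Z$ to the maximal toric quotient of $G'$ has finite kernel. So there is a homomorphism $G'\to Z$ which restricts to multiplication by some $n\ge1$ on $Z$. Its kernel $G''$ is a central extension of $G$ by $Z[n]$. Write $n=p^an'$ with $p\nmid n'$.

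For a point $(y,\xi)$ of $Y\times\sX_r$, the scheme $\operatorname{Isom}(y^*\sP,P_\xi)$ is a torsor under the twist of $G$ by $y^*\sP$. Let $\sZ_r\to Y\times\sX_r$ be the gerbe of its lifts to the corresponding twist of $G''$. It is banded by $Z[n]$. It is therefore the fiber product of a $Z[p^a]$-gerbe $\sG^{(r)}$ and a $Z[n']$-gerbe $\sZ'_r$. By Lemma~\ref{lem:sylow}(1), $\sG^{(r)}$ is a $p$-tower over $Y_{K_1}$.

Extending the structure group from $G''$ to $G'$, a point of $\sZ_r(S)$ gives a $G'_{y^*\sP}$-torsor $Q$ on $S$, together with morphisms
\begin{equation}\label{eq:Q}
Q\to\operatorname{Isom}(y^*\sP,P_\xi)\to X^\circ .
\end{equation}
Conversely, let $x\in X^\circ(L)$ be a point whose image in $\sX$ has been lifted to $\sX_r$. It trivializes $\operatorname{Isom}(y^*\sP,P_\xi)$, so it defines a point $\tilde x\in\sZ_r(L)$. The associated torsor $Q$ has an $L$-point which maps to $x$.

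Let $\ell$ be the length of the tower $\sG^{(1)}$, and put $m=p^\ell$. An extension of degree $p$ of a $p$-adic field kills the $p$-torsion in its Brauer group. So if $K_2/K_1$ is finite with uniformizer $\pi_0$, the fiber of $\sG^{(1)}$ at any point of $Y(K_2)$ has a point over $K_2(\pi_0^{1/m})$. Since $\sG^{(1)}$ maps to $\sG^{(r)}$, the same is true for every $r$, with the same $m$.

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{thm:ram}]
The group $\CH_0(X)$ is generated by the points of $X^\circ$. Call a point of $X^\circ$ \emph{liftable} if its image in $\sX$ lifts to some $\sX_r$. By Lemma~\ref{lem:sylow}, it suffices to replace $K$ by $K_1$ and prove the following.

\emph{Claim.} If $x\in X^\circ(L)$ is liftable, then $[x]\in\CH_0^{\le m}(X)+p\,\CH_0(X)$.

We argue by induction on the ramification index $e$ of $L$, for all finite unramified extensions of $K$ simultaneously. We may assume that $e>m$. We may also assume that $L/K$ is totally ramified, and we use the notation of \S~\ref{sec:split}.

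Let $\sY$ be a smooth proper model of $Y$. The image of $x$ in $Y$ extends to an $\sO_L$-point of $\sY$. By smoothness, this point lifts to a morphism $\Spec O\{t\}\to\sY$. We pull our gerbes back along the resulting map $D\to Y$.

Consider first $\sZ'_r$. The band of $\sX_r$ is a $p$-group, and smooth morphisms are locally acyclic for coefficients of order prime to $p$. Hence
\[
H^2(D\times\sX_r,Z[n'])=H^2(K,Z[n']).
\]
A class in this group dies over an unramified extension of $K$ of degree prime to $p$. We may pass to this extension, since it does not change $e$ and it multiplies $[x]$ by an integer prime to $p$. So we may assume that $\sZ'_r$ has a section over $D\times\sX_r$.

Now apply Theorem~\ref{thm:split} to the tower $\sG^{(r)}$ over $D$ and to the image of $\tilde x$. Together with the section of $\sZ'_r$, this gives a point of $\sZ_r(R[1/p])$. Its restriction to $L$ differs from $\tilde x$ by an element of $H^1(L,Z[n'])$. This element has trivial image in $H^1(L,Z)$, because the latter is a $p$-group by Lemma~\ref{lem:sylow}(1). So the fiber over $L$ of the torsor $Q$ in \eqref{eq:Q} still has an $L$-point which maps to $x$.

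All these data descend to the generic fiber $C^\circ$ of a regular $O$-scheme of finite type whose Henselization at a closed point $z$ is $R$. The surjection $R\to\sO_L$ defines a closed point $c\in C^\circ$ with residue field $L$ which specializes to $z$. In the notation of Proposition~\ref{prop:curve}, we have $\gamma(c)=[x]$.

By Lemma~\ref{lem:move}, the point $c$ is linearly equivalent to a divisor $\sum n_ic_i$ supported in $C^\circ$, where each $c_i$ has ramification index at most $\max(m,e-m)<e$. Proposition~\ref{prop:curve} gives
\[
[x]\equiv\sum_i n_i\gamma(c_i)\pmod{p\,\CH_0(X)}.
\]
Each $\gamma(c_i)$ is the class of a $K(c_i)$-point of $X^\circ$. This point is liftable, because $C^\circ$ maps to $\sX_r$. The induction hypothesis now proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
The group $\CH_0(X)/p$ is finite by Theorem~\ref{thm:ram} and Proposition~\ref{prop:finite}. For a prime $l\ne p$, the group $\CH_0(X)/l$ is finite for every smooth projective $K$-variety by \cite{SS} and \cite{CT11}. Hence $\CH_0(X)/n$ is finite for every $n$.

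For the corollary, recall that $A_0$ is a stable birational invariant of smooth projective varieties. So we may take $X$ to be a compactification of a homogeneous space. It is rationally connected, and $A_0(X)$ is therefore killed by some $n\ge1$. Thus $A_0(X)$ injects into $\CH_0(X)/n$, which is finite by the theorem for $Y=\Spec K$ and $\sP$ trivial. Finally, $\A^n/H$ is stably birational to $\mathrm{GL}_n/H$ by the no-name lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} E.~Bayer-Fluckiger and R.~Parimala, \emph{Galois cohomology of the classical groups over fields of cohomological dimension $\le2$}, Invent. Math. \textbf{122} (1995).

\bibitem{BK} F.~Binda and A.~Krishna, \emph{Rigidity for relative 0-cycles}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (2021).

\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{CGR} V.~Chernousov, P.~Gille and Z.~Reichstein, \emph{Resolving $G$-torsors by abelian base extensions}, J. Algebra \textbf{296} (2006).

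\bibitem{CT83} J.-L.~Colliot-Th\'el\`ene, \emph{Hilbert's theorem 90 for $K_2$, with application to the Chow groups of rational surfaces}, Invent. Math. \textbf{71} (1983).

\bibitem{CT95} J.-L.~Colliot-Th\'el\`ene, \emph{L'arithm\'etique du groupe de Chow des z\'ero-cycles}, J. Th\'eor. Nombres Bordeaux \textbf{7} (1995).

\bibitem{CT05} J.-L.~Colliot-Th\'el\`ene, \emph{Un th\'eor\`eme de finitude pour le groupe de Chow des z\'ero-cycles d'un groupe alg\'ebrique lin\'eaire sur un corps $p$-adique}, Invent. Math. \textbf{159} (2005).

\bibitem{CT08} J.-L.~Colliot-Th\'el\`ene, \emph{R\'esolutions flasques des groupes lin\'eaires connexes}, J. reine angew. Math. \textbf{618} (2008).

\bibitem{CT11} J.-L.~Colliot-Th\'el\`ene, \emph{Groupe de Chow des z\'ero-cycles sur les vari\'et\'es $p$-adiques}, S\'eminaire Bourbaki, Ast\'erisque \textbf{339} (2011).

\bibitem{EK} H.~Esnault and M.~Kerz, \emph{A finiteness theorem for Galois representations of function fields over finite fields (after Deligne)}, Acta Math. Vietnam. \textbf{37} (2012).

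\bibitem{EW} H.~Esnault and O.~Wittenberg, \emph{On the cycle class map for zero-cycles over local fields}, with an appendix by S.~Bloch, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

\bibitem{FP} R.~Fedorov and I.~Panin, \emph{A proof of the Grothendieck--Serre conjecture on principal bundles over regular local rings containing infinite fields}, Publ. Math. IH\'ES \textbf{122} (2015).

\bibitem{GR} E.~Gazaki and J.~Rathore, \emph{Zero-cycles on quasi-projective surfaces over $p$-adic fields}, arXiv:2507.20076.

\bibitem{Gille01} P.~Gille, \emph{Cohomologie galoisienne des groupes quasi-d\'eploy\'es sur des corps de dimension cohomologique $\le2$}, Compositio Math. \textbf{125} (2001).

\bibitem{Gille19} P.~Gille, \emph{Groupes alg\'ebriques semi-simples en dimension cohomologique $\le2$}, Lecture Notes in Math. \textbf{2238}, Springer, 2019.

\bibitem{HW} Y.~Harpaz and O.~Wittenberg, \emph{Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse}, J. Amer. Math. Soc. \textbf{33} (2020).

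\bibitem{ILA} D.~Izquierdo and G.~Lucchini Arteche, \emph{Transfer principles for Galois cohomology and Serre's conjecture II}, arXiv:2308.00903.

\bibitem{Kato} K.~Kato, \emph{A Hasse principle for two dimensional global fields}, J. reine angew. Math. \textbf{366} (1986).

\bibitem{Katz} N.~Katz, \emph{Local-to-global extensions of representations of fundamental groups}, Ann. Inst. Fourier \textbf{36} (1986).

\bibitem{KS} J.~Koll\'ar and E.~Szab\'o, \emph{Rationally connected varieties over finite fields}, Duke Math. J. \textbf{120} (2003).

\bibitem{PS} R.~Parimala and V.~Suresh, \emph{Zero-cycles on quadric fibrations: finiteness theorems and the cycle map}, Invent. Math. \textbf{122} (1995).

\bibitem{Poonen} B.~Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. \textbf{160} (2004).

\bibitem{Pop} F.~Pop, \emph{The Oort conjecture on lifting covers of curves}, Ann. of Math. \textbf{180} (2014).

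\bibitem{RS} W.~Raskind and M.~Spiess, \emph{Milnor $K$-groups and zero-cycles on products of curves over $p$-adic fields}, Compositio Math. \textbf{121} (2000).

\bibitem{Saito} S.~Saito, \emph{Class field theory for two-dimensional local rings}, Adv. Stud. Pure Math. \textbf{12} (1987).

\bibitem{SS} S.~Saito and K.~Sato, \emph{A finiteness theorem for zero-cycles over $p$-adic fields}, Ann. of Math. \textbf{172} (2010).

\bibitem{Springer} T.~A.~Springer, \emph{Nonabelian $H^2$ in Galois cohomology}, Proc. Sympos. Pure Math. \textbf{9} (1966).

\bibitem{Strano} R.~Strano, \emph{On the \'etale cohomology of Hensel rings}, Comm. Algebra \textbf{12} (1984).

\bibitem{Vos} V.~E.~Voskresenski\u{\i}, \emph{Problems in $R$-equivalence of semisimple groups}, Zap. Nauchn. Sem. LOMI \textbf{86} (1979).

\end{thebibliography}
\end{document}
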